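\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator\var{var}
\DeclareMathOperator\cov{cov}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\bw{\beta_{\mathrm W}}
\def\mw{m_{\mathrm W}}

\begin{document}

\title{Infinite cycles and the Curie temperature of the quantum Heisenberg
ferromagnet on lattices of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}

\medskip\noindent We study the quantum Heisenberg ferromagnet of arbitrary spin on $\Z^d$, either with nearest-neighbour couplings as $d\to\infty$, or in a fixed dimension $d\ge3$ as the range of the interaction grows. We prove that the Curie temperature converges to its mean-field value, and that the spontaneous magnetization converges to the Weiss curve uniformly in the temperature. For the underlying model of random transpositions weighted by the number of cycles, this means that infinite cycles appear on the lattice asymptotically at the critical time of the complete graph. Order was previously known for the nearest-neighbour model at sufficiently low temperature. The proof combines negative dependence with a percolation argument which works however small the density of long cycles is.

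\bigskip\noindent\textbf{Keywords}\ quantum Heisenberg ferromagnet, random transpositions, infinite cycles, Curie temperature, mean-field limit, stable polynomials

\section{Introduction}

\subsection{Basic result}

Fix a spin $S\in\{\frac12,1,\frac32,\ldots\}$ and put $n=2S$. We consider two families of couplings $J$ on $\Z^d$, normalised by $J(x,x)=0$ and $\sum_yJ(x,y)=1$. Each has a parameter $D$ which plays the role of the degree.
\begin{itemize}
\item[(NN)] $J(x,y)=1/(2d)$ for nearest neighbours, and $D=2d$.
\item[(Kac)] The dimension $d\ge3$ is fixed, $J(x,y)$ is proportional to $g((x-y)/L)$ for $x\ne y$, and $D=L^d$. Here $g\ge0$ is a fixed even continuous function of compact support with $g(0)>0$.
\end{itemize}
In both cases $J\le C/D$. For a finite set $\Lambda\subset\Z^d$ and $h\ge0$, the Hamiltonian is
\begin{equation}\label{H}
H=-2\sum_{\{x,y\}\subset\Lambda}J(x,y)\,\mathbf S_x\cdot\mathbf S_y-\sum_{x\in\Lambda}h_xS^3_x,
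\qquad h_x=h+n\sum_{y\notin\Lambda}J(x,y).
\end{equation}
The sum in $h_x$ represents spins frozen upwards outside $\Lambda$. Omitting it gives the free boundary condition. Write $m_\Lambda(x,h)=\langle S^3_x\rangle/S$ for the magnetization at inverse temperature $\beta$. Let $p(\beta,h)$ be the limit of $|\Lambda|^{-1}\log\operatorname{Tr}e^{-\beta H}$ along cubes. The \emph{spontaneous magnetization} is $m^*(\beta)=(\beta S)^{-1}\partial_hp(\beta,0^+)$. By convexity, for any $h>0$ and either boundary condition,
\begin{equation}\label{convex}
\limsup_\Lambda\frac1{|\Lambda|}\sum_{x\in\Lambda}m_\Lambda(x,0)\le m^*(\beta)\le\liminf_\Lambda\frac1{|\Lambda|}\sum_{x\in\Lambda}m_\Lambda(x,h).
\end{equation}

The molecular field theory of Weiss predicts that $m^*(\beta)$ is close to the largest solution $\mw(\beta)$ of
$$
m=B(\beta nm),\qquad\text{where}\quad B(\lambda)=\frac{\sum_{k=0}^n(1-2k/n)e^{-k\lambda}}{\sum_{k=0}^ne^{-k\lambda}}.
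$$
The Brillouin function $B$ is increasing and strictly concave on $[0,\infty)$. Hence $\mw$ is continuous, and it is positive exactly when $\beta$ exceeds
$$
\bw=\frac6{n(n+2)}=\frac3{2S(S+1)}.
$$

For classical spins, such predictions have been justified by reflection positivity \cite{FSS,KS,BC} and, for Ising spins, by contour methods \cite{CP}. Reflection positivity also gives order in quantum antiferromagnets \cite{DLS}, but it fails for the quantum ferromagnet \cite{Speer}. The existence of an ordered phase was proved only recently \cite{OA}: for nearest-neighbour couplings in $d\ge3$ and at sufficiently low temperature, there is an equilibrium state with magnetization at least $S/4$. Our main result locates the transition and identifies the whole magnetization curve.

\begin{theorem}\label{T:main}
Fix $S$ and $0<\delta<\bw$. In both families, if $D$ is large enough, then
$$
m^*(\beta)=0\ \text{ for all }\beta\le\bw-\delta,\qquad m^*(\beta)>0\ \text{ for all }\beta\ge\bw+\delta.
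$$
Moreover, $\sup_{\beta>0}|m^*(\beta)-\mw(\beta)|\to0$ as $D\to\infty$.
\end{theorem}

The field is removed here before $D$ is sent to infinity. This distinguishes the theorem from limit theorems for the free energy in the manner of Lebowitz and Penrose \cite{LP}. Those are insensitive to the dimension, whereas $m^*$ vanishes for every finite range when $d\le2$ \cite{MW}.

\subsection{Cycles of random transpositions}

We use the representation of T\'oth \cite{Toth}, extended to all spins by Nachtergaele \cite{Nacht}. Above each site $x\in\Lambda$ place $n$ copies of the time interval $[0,\beta]$, called \emph{sheets}. Join their ends to their beginnings by a uniform permutation, called a \emph{gluing}. Between any two sheets above sites $x\ne y$, put \emph{links} at the times of a Poisson process of rate $J(x,y)$. On each sheet above $x$, put \emph{marks} at rate $h_x$. All these choices are independent.

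A particle which moves forward in time and crosses every link it meets traces out a \emph{loop} $\gamma$. Its length $|\gamma|$ is the time this takes. A loop with no mark is a \emph{hole}. We weight each configuration by $2^{\#\text{holes}}$. The spin system is recovered by giving the spin $+$ to marked loops and independent fair spins to holes. In particular, $m_\Lambda(x,h)$ is the probability that a given sheet above $x$ lies, at a given time, on a marked loop. When $h=0$ the marks stand for links to the exterior, so $m_\Lambda(x,0)$ is the probability that the loop reaches the boundary. When $n=1$, the loops are the cycles of a product of random transpositions.

For the free boundary condition and $h=0$, let $\chi_\Lambda(x)$ be the mean length of the loop through a given sheet above $x$ at a given time.

\begin{theorem}\label{T:cycles}
Fix $S$ and $0<\delta<\bw$. If $D$ is large enough, the following hold for every finite $\Lambda$ and every $x\in\Lambda$.
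\begin{itemize}
\item[(i)] If $\beta\le\bw-\delta$, then $\chi_\Lambda(x)\le2n\bw^2/\delta$.
\item[(ii)] For every $\beta>0$, we have $m_\Lambda(x,0)\ge\mw(\beta)-\delta$.
\end{itemize}
\end{theorem}

Thus, in any local limit as $\Lambda\uparrow\Z^d$ of the measures in (ii), a given point lies on an infinite cycle with probability at least $\mw(\beta)-\delta$.

On the complete graph and without the weight, the time at which giant cycles appear was found by Schramm \cite{Schramm}. Berestycki \cite{Ber} gave a short proof and, with the Heisenberg model in mind, raised the question of high-dimensional graphs. That question is our starting point. For the unweighted model, long cycles have since been found on the hypercube \cite{KMU}, and infinite cycles on $\Z^d$ for $d\ge5$ and large times \cite{ES}. For the weighted model, the critical point is known on the complete graph (see \cite{Bj} and the references there). Macroscopic cycles have been obtained at low enough temperature on the Hamming graph \cite{AKM} and on sparse random graphs \cite{Pou,Kl}.

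\begin{rmk}\emph{We do not prove that the transition is unique inside the shrinking window around $\bw$. Nor do we treat macroscopic cycles on finite tori or hypercubes.}
\end{rmk}

\subsection{Heuristics}

Force the spin at one space-time point to point up. We call this a \emph{pin}. Given the holes, a trajectory leaving the pin ends in the same way as a random walk which jumps only to sheets not occupied by holes. If these sheets have density $m$, the walk leaves its site at rate $nm$. If it does not come back after leaving, then it returns to the pin with probability $e^{-\beta nm}$. Removing the pin turns this into the equation $m=B(\beta nm)$.

Everything therefore depends on the walk being transient, and transience in turn depends on the holes. To the best of our recollection, the scheme of adding pins, using stable polynomials and conditioning on unpinned loops comes from \cite{OA}. Lemmas \ref{L:stable} and \ref{L:walk} should not be regarded as new. We prove them in the form needed here, and use no result of \cite{OA}.

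The difficulty near $\bw$ is that holes fill almost all of space, so they cannot be treated as rare defects. We show that on a set between whose points few trajectories travel, holes are nearly independent, even at the level of large deviations (Proposition \ref{P:block}). Among many short parallel paths one is then very likely to be usable, whatever the value of $m>0$. Bundles of such paths form a transient three-dimensional network. This makes travel between pins rarer than was assumed, and a continuity argument in $h$ closes the circle.

\medskip\textbf{Organisation of the paper:} Section \ref{S:sub} treats $\beta<\bw$ and is independent of the rest. Section \ref{S:pins} contains the estimates on holes, Section \ref{S:walk} those on the walk, and Section \ref{S:perc} the percolation argument. They are combined in Section \ref{S:proof}. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $S$ and, in the Kac family, on $d$ and $g$.

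\section{Short cycles below the critical time}\label{S:sub}

In this section the boundary condition is free, and $\E$ refers to the loop measure with $h=0$. We use the Lee--Yang theorem of Asano, Suzuki and Fisher \cite{Asano,SF}: the partition function of \eqref{H} does not vanish if all the fields $h_x$ have positive real part. The next lemma is a variant of inequalities of Newman \cite{N75}.

\begin{lemma}\label{L:LY}
Let $f:\Lambda\to[0,\infty)$, and let $a(\gamma)$ be the integral of $f$ along the loop $\gamma$. Put $A=\sum_\gamma a(\gamma)|\gamma|$ and $q=\sum_\gamma a(\gamma)^2$. Then $\E[Aq]\le3\,\E[A]\,\E[q]$. Also, $\sum_xm_\Lambda(x,h)\le\frac h2\sum_x\chi_\Lambda(x)$.
\end{lemma}

\begin{proof}
Give the loops independent fair signs $s_\gamma$, and set $M=\sum s_\gamma|\gamma|$ and $F=\sum s_\gamma a(\gamma)$. Up to a constant, $Z(u,\lambda)=\E e^{uM+\lambda F}$ is the partition function with fields $2(u+\lambda f(x))$. So it is nonzero when $\Re u,\Re\lambda>0$, and $Z(0,\lambda)\ne0$ for $\Re\lambda>0$ by Hurwitz's theorem.

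Fix such a $\lambda$. Then $Z$ is a Laurent polynomial in $e^{\beta u}$. Its extreme coefficients are nonzero, since $F$ is deterministic when all signs agree. Hence it is a multiple of $\prod_{r=1}^{n|\Lambda|}(e^{\beta u}-\zeta_re^{-\beta u})$ with all $|\zeta_r|\le1$. It follows that
$$
G(\lambda):=\frac{\E[Me^{\lambda F}]}{\E[e^{\lambda F}]}=\beta\sum_r\frac{1+\zeta_r}{1-\zeta_r}
$$
has nonnegative real part. The function $G$ is also odd, real on the real axis and analytic at $0$. Its Herglotz representation therefore reads $G(\lambda)=c_0\lambda+\int\lambda(\lambda^2+t^2)^{-1}\nu(dt)$, where $c_0\ge0$ and $\nu$ is a positive measure vanishing near $0$. Thus $G'''(0)\le0$, which says that
$$
\E[MF^3]\le3\,\E[MF]\,\E[F^2]=3\,\E[A]\,\E[q].
$$
Given the loops, the mean of $MF^3$ is $3Aq-2\sum a(\gamma)^3|\gamma|\ge Aq$. This proves the first claim. The second is the inequality $G(h/2)\le(h/2)G'(0)$ for $f\equiv1$.
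\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cycles}(i)]
Let $K=2n\bw^2/\delta$. We use induction on $|\Lambda|$, the case of one site being clear. Sample the loops on $\Lambda\setminus\{x\}$ from their own measure, with expectation $\E'$, and define $a,A,q$ with $f=J(x,\cdot)$. By induction, and since $a(\gamma)\le C|\gamma|/D$,
\begin{equation}\label{Aq}
\E'[A]=n\beta\sum_{z\in\Lambda\setminus\{x\}}J(x,z)\chi_{\Lambda\setminus\{x\}}(z)\le n\beta K,\qquad\E'[q]\le CK/D.
\end{equation}
Next sample the gluing at $x$ with weight $2^{\#\text{cycles}}$. Under this Ewens law, the cycle $\cC$ through the given sheet has $(n+2)/3$ sheets on average. Finally add the Poisson links at $x$. Their number $N$ has a deterministic mean $\lambda_0\le n^2\bw$. If they change the number of loops by $\Delta$, then weighting by $2^\Delta$ produces the measure on $\Lambda$. As $|\Delta|\le N$, the normalising constant is at least $e^{-\lambda_0/2}$.

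The loop through the given sheet has length at most $n\beta$ plus the total length of the old loops connected to $\cC$ by the new links. Let $\cT$ be the event that no old loop receives two links. Fix the old loops, and one of them, $\gamma$.

On $\cT$ we have $\Delta=-N$, and $\gamma$ can be connected to $\cC$ only by a direct link. The mean of $2^{-N}$ times the number of such links is $e^{-\lambda_0/2}a(\gamma)(n+2)/6$. If $\cT$ fails and $\gamma$ receives a link, then either $\gamma$ or another old loop receives two. The mean of $2^N$ on this event is at most $Ca(\gamma)(a(\gamma)+q)\le Ca(\gamma)\sqrt q$. Therefore
$$
\chi_\Lambda(x)\le n\beta+\frac{n+2}6\,\E'[A]+C\,\E'[A\sqrt q].
$$
By Cauchy--Schwarz and Lemma \ref{L:LY}, $\E'[A\sqrt q]\le\E'[A](3\E'[q])^{1/2}$. So \eqref{Aq} gives
$$
\chi_\Lambda(x)\le n\bw+(1-\delta/\bw)K+CK^{3/2}D^{-1/2},
$$
which is at most $K$ when $D$ is large.
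\end{proof}

\section{Pins and negative dependence}\label{S:pins}

\subsection{Adding and removing pins}

We return to the boundary condition in \eqref{H}. A \emph{point} is a pair $y=(x,t)$ with $t\in\R/\beta\Z$. Let $T$ be a finite set of points above $\Lambda$, the \emph{pins}. A \emph{stop} is a mark or a pin, and a pin acts on all $n$ sheets. From now on a hole is a loop with no stop. The stops cut the other loops into \emph{strands}.

Let $Z_T$ be the mean of $2^{\#\text{holes}}$, and let $\P_T$ be the correspondingly weighted law. Let $\theta(y)$ be the fraction of the sheets at $y$ which do not lie on holes, with $\theta=1$ outside $\Lambda$. Thus $m_\Lambda(x,h)=\E_\emptyset\theta(x,t)$. We call $y$ \emph{blocked} if $\theta(y)=0$.

Links and marks choose their sheets uniformly. So moving a gluing in time, or inserting further independent uniform gluings, only relabels the sheets. We place a gluing at each pin, and keep the one at time $0$ only above sites with no pin. The gluings at pins are then independent of the strands. The family of laws $\P_T$ is invariant under rotations and reflections of time. We shall often use two further facts.
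\begin{itemize}
\item[(F1)] One pin changes the number of holes by at most $n$. Hence each of $\P_T$ and $\P_{T\cup\{y\}}$ is at most $2^n$ times the other.
\item[(F2)] One link changes it by at most one. By the Mecke formula, the conditional intensity of links under $\P_T$ is at most twice their Poisson intensity.
\end{itemize}

For $y\in Y\subset T$, let $j_y$ be the number of strands from $y$ to $y$, and let $N_y=N_y(Y)$ be the number of strands from $Y$ to $y$. Put
$$
\kappa_T(Y)=\sum_{y\in Y}\E_T[N_y-j_y].
$$
This is the mean number of strands joining distinct pins of $Y$.

Removing the pins of $Y$ creates some new holes. With $\phi(j)=(n+1)/(n+1-j)$, we have
\begin{equation}\label{unpin}
\E_T\big[2^{\#\text{new holes}}\mid\text{strands}\big]\le\prod_{y\in Y}\phi(N_y),\quad\text{with equality if }|Y|=1.
\end{equation}
Indeed, glue the ends of the strands from $Y$ to $Y$ one at a time. If $i$ ends have already been glued at $y$, the next has $n-i$ choices. At most one of these closes a hole, and exactly one does if $Y=\{y\}$. Finally, $\prod_{i<j}(1+\frac1{n-i})=\phi(j)$.

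For one pin $y$ we need a finer formula. Let $r_k$ be the $\P_T$-probability that the strands leaving $y$ on sheets $1,\ldots,k$ all end at $y$. By exchangeability, $r_k=\E_T\binom{j_y}k/\binom nk$. The weight $2^{\#\text{new holes}}$ counts the unions of new holes, and a given set of $k$ strands from $y$ to $y$ forms such a union with probability $1/\binom nk$. On average, such a union contains half of the sheets at $y$ which lie on holes. Hence
\begin{equation}\label{onepin}
\E_{T\setminus\{y\}}\theta(y)=\frac{\sum_{k=0}^n(1-2k/n)r_k}{\sum_{k=0}^nr_k},\qquad r_0=1.
\end{equation}

\subsection{Stable polynomials}

A polynomial is \emph{stable} if it has no zero with all its variables in the open upper half-plane. Differentiation, substitution of real values and passage to a limit give a stable polynomial or zero. We use three results on polynomials $f$ which are stable and affine in each variable.
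\begin{itemize}
\item A convex combination of $f$ and of $f$ with two variables exchanged is stable \cite[Theorem 4.20]{BBL}.
\item If $f$ is real, then $\partial_if\,\partial_jf\ge f\,\partial_i\partial_jf$ at all real points \cite[Theorem 5.6]{Br}.
\item If $f$ is the generating function of a family of indicators, then these are negatively associated: increasing functions of disjoint subfamilies have nonpositive covariance \cite[Theorem 4.9]{BBL}.
\end{itemize}

\begin{lemma}\label{L:stable}
Attach a variable $\xi_a$ to each sheet $a$ leaving a pin, and a variable $\eta_c$ to each sheet $c$ entering a pin. Then $f=\E_T\prod(1-\xi_a\eta_c)$ is stable, where the product is over all strands $a\to c$ from a pin to a pin.
\end{lemma}

\begin{proof}
Cut all sheets at time $0$ and at the time of each pin. In each resulting slab, start from the stable polynomial $\prod_v(1-\xi_v\eta_v)$, with one factor per sheet, and let time run in small steps. A link exchanges two $\eta$ variables, so averaging over its presence preserves stability. The same holds for a uniform gluing, which is a limit of such operations. A mark sets one $\eta$ variable to zero, so averaging over its presence multiplies that variable by a positive constant. In the limit of small steps we obtain a stable polynomial for each slab.

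Take the product of these, and undo each cut which is not at a pin. To join an end $\eta$ to a beginning $\xi$, apply $1-\partial_\xi\partial_\eta$ and set $\xi=\eta=0$. This turns $(1-\xi_a\eta)(1-\xi\eta_c)$ into $1-\xi_a\eta_c$. It turns $1-\xi\eta$ into $2$, the weight of a hole. It gives the factor $1$ if either piece is marked. The operation preserves stability \cite{LS}, because it amounts to substituting $\eta=-1/\xi$, multiplying by $\xi$ and differentiating at $\xi=0$. The final polynomial is $Z_Tf$.
\end{proof}

\begin{lemma}\label{L:indep}
For $Y\subset T$, the variables $(N_y)_{y\in Y}$ are negatively associated under $\P_T$. If $|Y|\le4$, the law of $(j_y)_{y\in Y}$ is within $C\kappa_T(Y)$ in total variation of the product of its marginals.
\end{lemma}

\begin{proof}
Set $\xi=-1$ on $Y$, $\xi=0$ elsewhere, and $\eta_c=z_c-1$. Then $f$ becomes the generating function of the set of ends of strands from $Y$. This gives the first claim.

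Let $\kappa=\kappa_T(Y)$, and take $y\ne y'$ in $Y$. Set $\xi=1$ at $y$, $\xi=-1$ at $y'$ and $\xi=0$ at all other stops. Let $X_c$ be the value of $\xi$ at the beginning of the strand ending in $c$. The second result above, at $\eta=0$, gives $\cov(X_c,X_{c'})\le0$ for $c\ne c'$. Outside an event of probability at most $\kappa$, the sum of the $X_c$ is $j_y$ at $y$ and $-j_{y'}$ at $y'$. So $\cov(j_y,j_{y'})\ge-C\kappa$, and hence $-C\kappa\le\cov(N_y,N_{y'})\le0$.

We finish as in \cite{N84}. Let $F$ be an indicator depending on $N_y$, and $G$ one depending on the other variables, whose sum we call $N'$. The functions $N_y\pm F$ and $N'\pm G$ are increasing. Adding the resulting covariance inequalities in pairs gives $|\cov(F,G)|\le|\cov(N_y,N')|\le C\kappa$. So the law of $(N_y)$ is within $C\kappa$ of a product, and the same is true of $(j_y)$.
\end{proof}

\begin{lemma}\label{L:two}
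Let $y\ne y'$ be points outside $T$, and let $\kappa=\kappa_{T\cup\{y,y'\}}(\{y,y'\})$. Then
$$
\log\frac{Z_T\,Z_{T\cup\{y,y'\}}}{Z_{T\cup\{y\}}Z_{T\cup\{y'\}}},\qquad\cov_T(\theta(y),\theta(y')),\qquad\E_{T\cup\{y\}}\theta(y')-\E_T\theta(y')
$$
are all bounded in absolute value by $C\kappa$.
\end{lemma}

\begin{proof}
Work under $\P_{T\cup\{y,y'\}}$. For each of the two pins, record the number of new holes and the value of $\theta$ there when that pin alone is removed. Given the strands, the two records are independent, with laws depending only on $j_y$ and $j_{y'}$ respectively. By Lemma \ref{L:indep}, they are within $C\kappa$ of being independent.

Unless a strand joins the two pins, removing both creates the same new holes as removing each separately. The three quantities are built from ratios of expectations of bounded functions, with denominators at least $1$. They vanish when the records are independent and no strand joins the pins, so they are $O(\kappa)$.
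\end{proof}

\subsection{Blocked points}

\begin{prop}\label{P:block}
There is a constant $C_1$ with the following property. Let $Y$ be disjoint from $T$, and be the disjoint union of sets $Y_1,\ldots,Y_\ell$ of at most four points each. Suppose that, for all $A\subset Y$ and $y\in Y$,
$$
\E_{T\cup A}\theta(y)\ge\mu\ge0\qquad\text{and}\qquad\kappa_{T\cup A}(A)\le\eps|A|.
$$
Then $\P_T(\text{each }Y_i\text{ contains a blocked point})\le\exp(-\ell(\mu^4-C_1\eps))$.
\end{prop}

\begin{proof}
Write $\hat\E=\E_{T\cup Y}$. We first estimate the cost of pinning $Y$. Let $A_s$ contain each point of $Y$ independently with probability $s$, and let $G(s)$ be the mean of $\log Z_{T\cup A_s}$. By \eqref{unpin}, $G'(1)=-\sum_y\log\hat\E\phi(j_y)$. The quantity $s^2G''(s)$ is the mean of the sum, over ordered pairs of distinct points of $A_s$, of the second difference of $\log Z$ obtained by removing these two pins. Lemma \ref{L:two} and the hypothesis give $|G''(s)|\le C\eps|Y|/s$. Since $G(0)=G(1)-G'(1)+\int_0^1sG''(s)\,ds$, we obtain
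\begin{equation}\label{denom}
\frac{Z_T}{Z_{T\cup Y}}\ge e^{-C\eps\ell}\prod_{y\in Y}\hat\E\phi(j_y).
\end{equation}

A point $y$ can be blocked after the removal of $Y$ only if $N_y=n$. By \eqref{unpin} and negative association, the probability in the statement is at most
\begin{equation}\label{numer}
\frac{Z_{T\cup Y}}{Z_T}\prod_{i=1}^\ell\hat\E\Big[\indic{\max_{Y_i}N_y=n}\prod_{y\in Y_i}\phi(N_y)\Big].
\end{equation}
Put $e_i=\sum_{y\in Y_i}\hat\E[N_y-j_y]$. Then $e_i\ge\kappa_{T\cup Y}(Y_i)$ and $\sum_ie_i\le4\eps\ell$. In the $i$th expectation we may replace the $N_y$ by the $j_y$, and make these independent by Lemma \ref{L:indep}, at a cost $Ce_i$. Moreover,
$$
\frac{\hat\E[\phi(j_y);\,j_y<n]}{\hat\E\phi(j_y)}=\P_{T\cup Y\setminus\{y\}}(y\text{ is not blocked})\ge\mu.
$$
So the $i$th expectation is at most $(1-\mu^4+Ce_i)\prod_{y\in Y_i}\hat\E\phi(j_y)$. Insert this and \eqref{denom} into \eqref{numer}.
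\end{proof}

\section{Random walk estimates}\label{S:walk}

\subsection{Conditioning on the holes}

Fix $Y\subset T$ and a set, possibly empty, of sheets leaving pins. Let $\omega$ consist of the holes and of the strands starting on these sheets, with the links, marks and portions of gluings that they use. Call a sheet \emph{free} at the times when it is not occupied by $\omega$.

For a free sheet $v$ at time $t$, let $u(v,t)$ be the indicator that the next stop is in $Y$, and put $\psi(v,t)=\E_T[u(v,t)\mid\omega]$. Each site outside $\Lambda$ is given $n$ free sheets with $\psi=0$. We write $J(v,v')$ for the coupling between the sites below $v$ and $v'$.

\begin{lemma}\label{L:walk}
While a sheet $v$ above $\Lambda$ is free and meets no pin or gluing, $\psi(v,\cdot)$ is absolutely continuous, and
\begin{equation}\label{ode}
-\partial_t\psi(v,t)=\sum_{v'\text{ free}}J(v,v')\big(\psi(v',t)-\psi(v,t)\big)-h\psi(v,t).
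\end{equation}
If $\omega$ consists of the holes alone, then
\begin{equation}\label{energy}
\int_0^\beta\sum_{\{v,v'\}\text{ free}}J(v,v')\big(\psi(v,t)-\psi(v',t)\big)^2dt\le\frac{n|Y|}2.
\end{equation}
\end{lemma}

\begin{proof}
A configuration gives rise to $\omega$ exactly when it contains the elements of $\omega$, has no other link or mark touching $\omega$, and satisfies the event $\cA$ that the free sheets carry no hole. The weight depends only on $\omega$. So, given $\omega$, the links and marks on free sheets are Poisson and the gluings of free sheets are uniform, all conditioned on $\cA$.

Cut two free sheets $v,v'$ at time $t$. We claim that
\begin{equation}\label{swap}
\mathbf 1_\cA\,\big(u(v',t^+)-u(v,t^+)\big)
\end{equation}
is the same for the two ways of reconnecting them. This is clear if both outgoing trajectories reach a stop before a cut. Otherwise, in either reconnection, there is a hole or the two trajectories have the same next stop, and \eqref{swap} is zero. In the same way, $\mathbf 1_\cA u(v,t^+)$ is unchanged when a mark is inserted at $(v,t)$.

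The difference $u(v,t^-)-u(v,t^+)$ equals $u(v',t^+)-u(v,t^+)$ at a link to $v'$, and $-u(v,t^+)$ at a mark. Sum these jumps over an interval and apply the Mecke formula. By the claim, the inserted link or mark can be ignored. This gives \eqref{ode}, where the sheets outside $\Lambda$ account for $h_x-h$.

For \eqref{energy}, follow $\sum_v\psi(v,t)^2$ around the time circle. By \eqref{ode}, its derivative is at least twice the integrand. Links used by holes only permute the values of $\psi$. At a gluing which is not at a pin, exchanging the images of two free incoming sheets and using \eqref{swap} shows that they have the same value of $\psi$. This value is the average of the outgoing ones, so the sum of squares does not drop there. It can drop only at the pins of $Y$, by at most $n$ at each. Periodicity gives \eqref{energy}.
\end{proof}

\subsection{The mean-field equation}

For $Y\subset T$, define
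$$
U_Y(x,t)=\sum_{z\in\Lambda}J(x,z)\,\E_T\big[\text{fraction of the sheets at }(z,t)\text{ whose next stop is in }Y\big].
$$
Let $\sigma$ be the supremum of $U_{\{y\}}(x,t)$ over all $T$, $y\in T$, $x$ and $t$. By reflection of time, $\sigma$ also bounds the same quantity defined with the previous stop. So by (F1), for $y\in T$,
\begin{equation}\label{sigmakappa}
\sum_{z\in\Lambda:\,(z,t)\ne y}J(x,z)\,\kappa_{T\cup\{(z,t)\}}(\{y,(z,t)\})\le C\sigma.
\end{equation}
Put $\rho(x,t)=\sum_zJ(x,z)\theta(z,t)$. If $t$ is not the time of a pin, then Lemma \ref{L:two} and \eqref{sigmakappa} give
\begin{equation}\label{var}
\var_T\rho(x,t)\le C(\sigma+1/D),
\end{equation}
where $1/D$ comes from the diagonal terms.

\begin{lemma}\label{L:local}
Let $y=(x,0)\in T$ and $0<\tau\le\beta$. Put
$$
\lambda=\int_0^\tau\big(h+n\,\E_T\rho(x,t)\big)dt,\qquad\cE=\tau(\sigma+1/D)^{1/2},\qquad\cE'=\cE+\indic{\tau<\beta}e^{-\lambda}.
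$$
\begin{itemize}
\item[(i)] If $\tau=\beta$ and $y$ is the only pin above $x$, then $|\E_{T\setminus\{y\}}\theta(y)-B(\lambda)|\le C\cE$.
\item[(ii)] In all other cases, $\E_{T\setminus\{y\}}\theta(y)\ge1-C\cE'$.
\item[(iii)] If $y\in Y\subset T$ and all points of $Y$ have time $0$, then the mean number of strands from $y$ to $Y\setminus\{y\}$ is at most $C\cE'+n^2\int_0^\tau U_Y(x,t)\,dt$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $1\le k\le n$. Include in $\omega$ the strands leaving $y$ on sheets $1,\ldots,k-1$, and let $\cR$ be the event that they all end at $y$. Let $v$ be sheet $k$, which is free at time $0^+$. Let $t_1\in(0,\beta]$ be the time of the next pin above $x$, and put $\tau'=\min(\tau,t_1)$.

Let $\cF$ be the event that $v$ ceases to be free at some time $t<\tau'$. At the first such time, a hole or strand of $\omega$ enters $v$ by a link from a sheet $v'$, and it uses that link only once. Delete the link and follow $v'$ backwards from time $t$. We reach $(x,t)$ before any stop in the case of a hole, and we reach $y$ in the case of a strand. By (F2), and by (F1) applied to an extra pin at $(x,t)$, it follows that $\P_T(\cF)\le C\tau\sigma$.

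Let $I(t)=\int_0^t\big(h+\sum_{v'\text{ free}}J(v,v')\big)ds$. On $\cR$, the integrand differs from $h+n\rho(x,s)$ only through sheets whose next stop is $y$. So \eqref{var} gives $\E_T[|I(\tau)-\lambda|;\cR]\le C\cE$. Outside $\cF$, solving \eqref{ode} gives
\begin{equation}\label{duhamel}
\psi(v,0^+)=e^{-I(\tau')}\psi(v,\tau'^-)+\int_0^{\tau'}e^{-I(t)}\sum_{v'\text{ free}}J(v,v')\psi(v',t)\,dt.
\end{equation}

Take first the target set $\{y\}$. Then $r_k=\E_T[\psi(v,0^+);\cR]$, and the integral has mean at most $n\tau\sigma$. In case (i) we have $\psi(v,\tau'^-)=1$, so $r_k=e^{-\lambda}r_{k-1}+O(\cE)$. In case (ii), either $\tau<t_1$, or $v$ runs into a pin other than $y$ and $\psi(v,\tau'^-)=0$. So $r_k\le r_1\le C\cE'$. Both claims now follow from \eqref{onepin}.

For (iii), take $k=1$ and the target set $Y\setminus\{y\}$, which has no point above $x$. The first term of \eqref{duhamel} vanishes unless $\tau<t_1$. The second has mean at most $n\int_0^\tau U_Y(x,t)\,dt$. Multiply by the number $n$ of sheets.
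\end{proof}

\section{Percolation estimates}\label{S:perc}

Our aim is to bound $U_Y$ using \eqref{energy} and Proposition \ref{P:block}. The proposition will be available only for thin sets, so we begin with a percolation lemma which needs no more than that.

\subsection{Paths in three dimensions}

On $\Z^3$ we use the sup norm, and put $w(b)=(1+|b|)^{-2}$. Call a finite set $W\subset\Z^3$ \emph{sparse} if its points are at least $8$ apart, and $\sum_{b'\in W}(1+|b-b'|)^{-1/2}\le2$ for all $b\in W$.

\begin{lemma}\label{L:paths}
Let $\cB\subset\Z^3$ be a finite random set with $\P(W\subset\cB)\le\eta^{|W|}$ for all sparse $W$. If $\eta$ is small enough, there are an event $\cG$ with $\P(\cG^c)\le C\eta$ and random variables $p(b)$ with $\|p(b)\|_2\le Cw(b)$ for which the following holds. On $\cG$, there is a probability measure on infinite self-avoiding nearest-neighbour paths from $0$ in $\Z^3\setminus\cB$ under which each $b$ is visited with probability at most $p(b)$.
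\end{lemma}

\begin{proof}
A cluster will mean a component of $\cB$ for the adjacency $|b-b'|=1$. We bound its radius by the tree embedding argument of Sznitman, as presented in \cite{Rath}.

Let $L_j=16^j$. For $b\in L_j\Z^3$, let $E_j(b)$ be the event that a cluster has points both within distance $L_j$ and beyond distance $2L_j$ from $b$. Such a cluster has points at distances exactly $L_j$ and $2L_j$. For $j\ge1$, choose $b_1,b_2\in L_{j-1}\Z^3$ within $L_{j-1}$ of these two points. Then $E_{j-1}(b_1)$ and $E_{j-1}(b_2)$ occur, and the pair $(b_1,b_2)$ has a bounded number of possible values.

Iterate down to level $0$, and there select a point of $\cB$ within distance $1$. The points selected below a vertex of level $i$ lie within $3L_i$ of it. Those below its two children are therefore at least $L_i-8L_{i-1}=L_i/2$ apart. The resulting set of $2^j$ points is sparse, since $\sum_{i\ge1}2^{i-1}(L_i/2)^{-1/2}<1$. There are at most $C^{2^j}$ possible sets, so $\P(E_j(b))\le(C\eta)^{2^j}$. Consequently, for all $b\in\Z^3$ and $r\ge0$,
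\begin{equation}\label{tail}
\P(b\in\cB\text{ and its cluster reaches distance }r\text{ from }b)\le(C\eta)^{\max(1,\,cr^{1/4})}.
\end{equation}

Let $\cG$ be the event that, for each cluster $\cC$, the origin is in the infinite nearest-neighbour component of $\Z^3\setminus\cC$. A cluster violating this meets both closed halves of the first axis. So \eqref{tail} gives $\P(\cG^c)\le C\eta$. The sites of that infinite component at distance $1$ from $\cC$ form a nearest-neighbour connected set \cite{Timar}, the outer boundary of $\cC$. It is disjoint from $\cB$.

Take a lattice path which follows a ray of uniformly random direction at bounded distance. It visits $b$ with probability at most $Cw(b)$. On $\cG$, reroute it as in \cite{AP}: just before it enters a cluster, follow the outer boundary to the site following its last visit to that cluster. Then erase loops. The new path visits $b$ with probability at most
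$$
p(b):=Cw(b)+C\sum_{b'\ne b}w(b')\indic{b'\in\cB\text{ and its cluster reaches distance }|b-b'|-1}.
$$
The bound on $\|p(b)\|_2$ follows from \eqref{tail} and $w(b')\le w(b)(1+|b-b'|)^2$.
\end{proof}

\subsection{Networks of short paths}

Fix an integer $R$, and let $D$ be large in terms of $R$. A \emph{network} rooted at $z\in\Z^d$ consists of sets $V_b$ of $R$ sites, indexed by $b\in\Z^3$ and with $z\in V_0$, together with \emph{connections} between every site of $V_b$ and every site of $V_{b'}$ when $b,b'$ are nearest neighbours. We allow the following networks.

\smallskip\noindent\emph{(Kac)} Let $L'=\lfloor cL\rfloor$, where $g\ge g(0)/2$ on $[-2c,2c]^d$. The set $V_b$ is any set of $R$ sites in the box $z+L'(b,0,\ldots,0)+[0,L')^d$. The connection between two sites is the edge joining them.

\smallskip\noindent\emph{(NN)} Choose $2R+3$ distinct coordinate vectors $a_1,a_2,a_3$, $e_1,\ldots,e_R$, $f_1,\ldots,f_R$. Put $\hat b=z-e_1+\sum_ib_ia_i$ and $V_b=\{\hat b+e_i:i\le R\}$. The sites $\hat b+e_i$ and $\hat b'+e_j$ have $R$ connections. The $k$th is the path with interior sites
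$$
\hat b+e_i+f_k,\qquad\hat b+f_k,\qquad\hat b'+f_k,\qquad\hat b'+e_j+f_k.
$$
These interiors are disjoint for different $k$.

\smallskip In both cases, every edge used has $J\ge c/D$. Let the \emph{cell} $Q_b$ be the union of the connections starting in $V_b$. Its size is bounded in terms of $R$, and cells whose indices are at least $3$ apart are disjoint. Call $X\subset\Z^d$ \emph{admissible} if $X\subset\bigcup_{b\in W}Q_b$ for some network and some sparse $W$. Singletons are admissible, and so are subsets of admissible sets. We write $C_R$ for constants which may depend on $R$.

\begin{lemma}\label{L:overlap}
Let $X$ be admissible. One can choose, for each $z$, a random network rooted at $z$ such that the functions on edges
$$
\Phi_x(e)=\sum_zJ(x,z)\sum_bw(b)\,\P(e\in Q_b\text{ in the network rooted at }z)
$$
satisfy $\big\|\sum_{x\in X}\Phi_x\big\|_{\ell^2}^2\le C_R|X|/D^2$.
\end{lemma}

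\begin{proof}
\emph{(Kac)} Choose the sets $V_b$ independently and uniformly, subject to $z\in V_0$. A given site other than $z$ is chosen with probability at most $C_R/D$, and a given site is the root with weight at most $C/D$. Hence
$$
\Phi_x(e)\le C_RD^{-2}\big(1+\operatorname{dist}(x,e)/L\big)^{-2}.
$$
Also, $\Phi_x$ is supported within distance $CL$ of $x+\R^3\times\{0\}$. A cube of side $L$ meets at most $CD^2$ relevant edges. So the edges at distance at least $rL$ from $x$ contribute at most $C_RD^{-2}/(1+r)$ to $\|\Phi_x\|^2$. Splitting the edges according to which of $x,x'$ is nearer, Cauchy--Schwarz gives
$$
\langle\Phi_x,\Phi_{x'}\rangle\le C_RD^{-2}\big(1+|x-x'|/L\big)^{-1/2}.
$$
By sparseness, the sum over $x'\in X$ is at most $C_R/D^2$.

\emph{(NN)} The sites of $X$ differ only in a set $I$ of $2R+3$ coordinates. Choose the coordinates of the new networks uniformly outside $I$. Then $\langle\Phi_x,\Phi_{x'}\rangle$ is the mean weighted overlap of two independent networks rooted at $x+s$ and $x'+s'$, where $s,s'$ are independent uniform unit steps. The overlap is at most $C_R$, because $\sum_bw(b)^2<\infty$.

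The overlap vanishes unless two conditions hold. First, the networks must share a coordinate, which has probability at most $C_R/d$. Second, $x+s-x'-s'$ must be supported on the union $I'$ of their coordinates. For $x=x'$ this requires that $s=s'$ or that $s$ has its direction in $I'$. For $x\ne x'$ it requires that $|x-x'|_1\le2$ and that $s$ or $s'$ has its direction in $I$. Given the coordinates, either event has probability at most $C_R/d$. Each $x$ has at most $C_R$ relevant partners $x'\in X$, and the result follows.
\end{proof}

\subsection{Escape from the pins}

Fix $\delta>0$, and put $\eps=\delta^4/(2C_1)$. For $\mu\ge\delta$, consider the following hypothesis on the system $(\Lambda,\beta,h)$.
\begin{itemize}
\item[(H)] For every $T$ and $y$, we have $\E_T\theta(y)\ge\mu$. For every $T$ and every $Y=X\times\{t\}\subset T$ with $X$ admissible, we have $\kappa_T(Y)\le\eps|Y|$.
\end{itemize}

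\begin{prop}\label{P:escape}
Assume (H), with $R$ large in terms of $\delta$ and $D$ large in terms of $R$. Let $0<\tau\le\beta$, and put
$$
\eta=(1+6R^2)e^{-R\delta^4/2},\qquad\alpha=C\tau\eta+C_R\sqrt{\tau/D}.
$$
If $X$ is admissible, $Y\subset T$ and $|Y|\le|X|$, then for every $s$,
$$
\sum_{x\in X}\int_s^{s+\tau}U_Y(x,t)\,dt\le\alpha|X|.
$$
If moreover $\sqrt\alpha\le\tau$, then $\sigma\le C(\sqrt\alpha+1/D)$.
\end{prop}

\begin{proof}
Fix a network rooted at $z$ and a time $t$ at which there is no pin. Put $b$ in $\cB$ if, at time $t$, all sites of $V_b$ are blocked, or some pair of sites in $V_b\times V_{b'}$, with $b'$ a neighbour of $b$, has a blocked site in the interior of each of its connections. The set $\cB$ is finite because $\Lambda$ is.

There are at most $1+6R^2$ possible reasons for $b\in\cB$. Each reason specifies $R$ disjoint subsets of $Q_b$, of size at most four, which all contain a blocked site. Sites outside $\Lambda$ are never blocked and can be discarded. By (H) and Proposition \ref{P:block}, we get $\P_T(W\subset\cB)\le\eta^{|W|}$ for all sparse $W$. So Lemma \ref{L:paths} applies.

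Let $\psi$ be as in \eqref{energy}. For an edge $e$, let $d_t(e)$ be the largest value of $|\psi(v,t)-\psi(v',t)|$ over free sheets $v,v'$ at its two ends. Put $d_t(e)=0$ if an end is blocked. An infinite path from $0$ in $\Z^3\setminus\cB$ lifts to a path of unblocked sites in the corresponding cells. The lift can start at $z$ if $z$ is not blocked, and it eventually leaves $\Lambda$, where $\psi=0$. Hence, on $\cG$, every free sheet $v$ above $z$ satisfies
$$
\psi(v,t)\le\sum_bp(b)\sum_{e\in Q_b}d_t(e).
$$
Take expectations, using $\psi\le1$ outside $\cG$ and Cauchy--Schwarz in each term. Then average over the roots and networks of Lemma \ref{L:overlap}. This gives
$$
\sum_{x\in X}U_Y(x,t)\le C\eta|X|+C\sum_e\sum_{x\in X}\Phi_x(e)\,\|d_t(e)\|_2
\le C\eta|X|+\frac{C_R\sqrt{|X|}}D\Big(\sum_e\E_Td_t(e)^2\Big)^{1/2},
$$
where $e$ runs over the edges with $J\ge c/D$. By \eqref{energy}, the last sum has time integral at most $CD|Y|$. Integrating proves the first claim.

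For the second, take $X=\{x\}$, $Y=\{y\}$ and $t<t'<t+\sqrt\alpha$. Let $z$ be a site other than that of $y$. A sheet above $z$ whose next stop at time $t$ is $y$ still has this property at time $t'$, unless there is a link at $z$ in between. By (F2),
$$
U_Y(x,t)\le U_Y(x,t')+C\sqrt\alpha+C/D.
$$
The average of $U_Y(x,t')$ over these $t'$ is at most $\sqrt\alpha$, by the first claim.
\end{proof}

\section{Emergence of infinite cycles and Theorem \ref{T:main}}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:cycles}(ii)]
It suffices to prove the bound with $2\delta$ in place of $\delta$, for $\delta<1/2$. We may then assume $\mw(\beta)\ge2\delta$. Put $\mu=\mw(\beta)-\delta$. By strict concavity of $B$, the difference $B(\beta n\mu)-\mu$ is positive. It is continuous in $\beta$ and tends to $\delta$ as $\beta\to\infty$. So there is $\zeta\in(0,\eps)$, depending only on $\delta$ and $S$, such that
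$$
1\ge B(\beta n\mu)\ge\mu+2\zeta.
$$
Let $\tau=\min(\beta,\beta_0)$, where $\beta_0\ge\bw$ is to be chosen.

Suppose that (H) holds for some $h\ge0$. In Lemma \ref{L:local} we then have $\lambda\ge\tau n\mu$. Choose first $\beta_0$, then $R$, and then $D$ large. Proposition \ref{P:escape} shows that both $\alpha$ and
$$
\cE'\le C\beta_0\big(\sqrt\alpha+1/D\big)^{1/2}+e^{-\beta_0n\delta}
$$
can be made as small as we wish, uniformly in $\beta$, $h$ and $\Lambda$. Parts (i) and (ii) of Lemma \ref{L:local}, applied to $T\cup\{y\}$, and part (iii), summed over $y\in Y$, then give
\begin{equation}\label{better}
\E_T\theta(y)\ge\mu+\zeta,\qquad\kappa_T(Y)\le(C\cE'+n^2\alpha)|Y|\le\zeta|Y|,
\end{equation}
for all $T$, $y$ and $Y$ as in (H). So (H) implies a strictly stronger statement.

Now fix $\beta$ and $\Lambda$, and vary $h$. Every loop has length at least $\beta$, and so does every strand between two pins with the same time. Hence $1-\E_T\theta(y)\le2e^{-\beta h}$ and $\kappa_T(Y)\le ne^{-\beta h}|Y|$, and (H) holds for large $h$.

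Integrating out the marks writes each of $1-\E_T\theta(y)$ and $\kappa_T(Y)$ as a ratio of positive combinations of terms $e^{-h\ell}$, with $0\le\ell\le n\beta|\Lambda|$. So their logarithms, when finite, are Lipschitz in $h$, uniformly in $T$, $y$ and $Y$. The set of $h\in[0,\infty)$ for which (H) holds is therefore closed, and by \eqref{better} it is also open. It thus contains $h=0$. Taking $T=\emptyset$ gives $m_\Lambda(x,0)\ge\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For $\beta\le\bw-\delta$, Theorem \ref{T:cycles}(i), Lemma \ref{L:LY} and \eqref{convex} give $m^*(\beta)\le hn\bw^2/\delta$ for every $h>0$. So $m^*(\beta)=0$. Theorem \ref{T:cycles}(ii) and \eqref{convex} give $m^*\ge\mw-o(1)$ uniformly in $\beta$. In particular, $m^*>0$ on $[\bw+\delta,\infty)$ for large $D$.

It remains to prove that $m^*\le\mw+o(1)$. Since $\mw\to1$ at infinity, we may restrict $\beta$ to a compact subinterval of $(0,\infty)$. Fix $h>0$. On a loop through a pin, the weight does not affect the marks. So the strands ending at a given pin cross a given time at most $n\sum_{k\ge0}e^{-k\beta h}$ times on average, and $\sigma=O(1/D)$ uniformly in $\Lambda$.

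Apply Lemma \ref{L:local}(i) with $T=\{y\}$. By Lemma \ref{L:two} and \eqref{sigmakappa}, we may replace $\E_{\{y\}}\rho$ by $\E_\emptyset\rho$ at a cost $C\sigma$. With $m_\Lambda=1$ outside $\Lambda$, we find
$$
m_\Lambda(x,h)=F_h\Big(\sum_zJ(x,z)\,m_\Lambda(z,h)\Big)+o(1),\qquad F_h(m)=B(\beta h+\beta nm).
$$
Iterate this $k$ times at sites far from the boundary, and use \eqref{convex} with $h=1/k$. For each fixed $k$ we obtain $m^*(\beta)\le F_{1/k}^{\circ k}(1)+o(1)$. As $k\to\infty$, the first term decreases to $\mw(\beta)$. The convergence is uniform on our interval by Dini's theorem, which finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AKM} R. Adamczak, M. Kotowski and P. Mi{\l}o\'s. Phase transition for the interchange and quantum Heisenberg models on the Hamming graph. arXiv:1808.08902.
\bibitem{AP} P. Antal and A. Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24 (1996).
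\bibitem{Asano} T. Asano. Theorems on the partition functions of the Heisenberg ferromagnets. \emph{J. Phys. Soc. Japan} 29 (1970).
\bibitem{Ber} N. Berestycki. Emergence of giant cycles and slowdown transition in random transpositions and $k$-cycles. \emph{Electron. J. Probab.} 16 (2011). arXiv:1004.3530.
\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238 (2003).
\bibitem{Bj} J. E. Bj\"ornberg. The free energy in a class of quantum spin systems and interchange processes. \emph{J. Math. Phys.} 57 (2016).
\bibitem{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem{Br} P. Br\"and\'en. Polynomials with the half-plane property and matroid theory. \emph{Adv. Math.} 216 (2007).
\bibitem{CP} M. Cassandro and E. Presutti. Phase transitions in Ising systems with long but finite range interactions. \emph{Markov Process. Related Fields} 2 (1996).
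\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18 (1978).
\bibitem{ES} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{KS} H. Kesten and R. H. Schonmann. Behavior in large dimensions of the Potts and Heisenberg models. \emph{Rev. Math. Phys.} 1 (1989).
\bibitem{Kl} A. Klippel. Macroscopic loops in the random loop model on sparse random graphs. arXiv:2604.20514.
\bibitem{KMU} R. Koteck\'y, P. Mi{\l}o\'s and D. Ueltschi. The random interchange process on the hypercube. \emph{Electron. Commun. Probab.} 21 (2016).
\bibitem{LP} J. L. Lebowitz and O. Penrose. Rigorous treatment of the van der Waals--Maxwell theory of the liquid-vapor transition. \emph{J. Math. Phys.} 7 (1966).
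\bibitem{LS} E. H. Lieb and A. D. Sokal. A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{MW} N. D. Mermin and H. Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17 (1966).
\bibitem{Nacht} B. Nachtergaele. Quasi-state decompositions for quantum spin systems. In \emph{Probability Theory and Mathematical Statistics (Vilnius, 1993)}, 1994.
\bibitem{N75} C. M. Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} 41 (1975).
\bibitem{N84} C. M. Newman. Asymptotic independence and limit theorems for positively and negatively dependent random variables. In \emph{Inequalities in Statistics and Probability}, IMS, 1984.
\bibitem{OA} OpenAI. Spontaneous magnetization in the quantum Heisenberg ferromagnet. Preprint, September 2026, github.com/openai/math.
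\bibitem{Pou} R. Poudevigne. Macroscopic cycles for the interchange and quantum Heisenberg models on random regular graphs. arXiv:2209.13370.
\bibitem{Rath} B. R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{Schramm} O. Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147 (2005).
\bibitem{Speer} E. R. Speer. Failure of reflection positivity in the quantum Heisenberg ferromagnet. \emph{Lett. Math. Phys.} 10 (1985).
\bibitem{SF} M. Suzuki and M. E. Fisher. Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models. \emph{J. Math. Phys.} 12 (1971).
\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{Toth} B. T\'oth. Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet. \emph{Lett. Math. Phys.} 28 (1993).
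\end{thebibliography}

\end{document}
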